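\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{cite,microtype,hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\En}{\mathcal{E}}
\DeclareMathOperator{\slack}{slack}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\diff}{diff}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{A Power Law for Near-Optimal Matchings of Random Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Choose $n$ red and $n$ blue points independently and uniformly from a cube of
dimension $d\ge3$. We prove that all red--blue matchings whose length is within a
factor $1+\varepsilon$ of the minimum agree with the minimum matching except on an
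$O(\varepsilon^{1/\alpha})$ fraction of the points. The bound holds in expectation
for the worst such matching, uniformly in $n$, and $\alpha$ is an absolute constant.
Thus the Euclidean assignment problem has Aldous's property of asymptotic essential
uniqueness, and its scaling exponent, in the sense of Aldous and Percus, is finite
and bounded independently of the dimension. The proof conditions on an optimal
solution of the dual linear program. The tight constraints then form a random
spanning tree of an electrical network, and we show that this tree has few disjoint
long paths.
\end{abstract}

\section{Introduction}

Suppose that we have matched $n$ random red points to $n$ random blue points, and
that the total length of our matching is only slightly more than the minimum. Have
we found most of the pairs of the minimum matching? For points in general position
the minimum is unique, but this says little about its competitors. One long
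alternating cycle could change a constant fraction of the pairs while hardly
changing the length.

\begin{definition}
Fix $d\ge3$ and a cube $Q\subset\R^d$ of volume $n$. The \emph{red points}
$x_1,\dots,x_n$ and \emph{blue points} $b_1,\dots,b_n$ are independent and uniform
in $Q$. A \emph{matching} is a permutation $\sigma$ of $\{1,\dots,n\}$, and its
\emph{length} is $\sum_i|x_i-b_{\sigma(i)}|$. We write $\sigma^*$ for the shortest
matching and $L$ for its length. The \emph{excess} $\exc(\sigma)$ is the length of
$\sigma$ minus $L$, and $\diff(\sigma)$ is the number of indices $i$ with
$\sigma(i)\ne\sigma^*(i)$.
\end{definition}

Throughout, $C$ denotes a constant that depends only on $d$ and may change from
line to line. At our scale a typical matched pair has bounded length:
\begin{equation}\label{eq:mean}
\E L\le Cn.
\end{equation}
This is classical for $d\ge3$; see~\cite{AKT}, or~\cite{GT} for the stronger fact
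that $\E L/n$ converges.

Aldous~\cite{Ald01} calls a random optimization problem \emph{asymptotically
essentially unique} if every solution that differs from the optimum in a $\delta$
fraction of its elements has relative excess at least some $\varepsilon(\delta)>0$,
however large the instance. Aldous and Percus~\cite{AP} proposed that
$\varepsilon(\delta)$ should behave like a power of $\delta$, with an exponent
that depends on the problem but not on the dimension. For matching they predicted
the exponent~$3$, from a cavity calculation for independent edge lengths and from
simulations of uncolored Euclidean points.

Here we prove a power-law lower bound on $\varepsilon(\delta)$ for the two-color
Euclidean problem. We know of no earlier bound of this kind for this problem. We do
not determine the exponent: our proof gives $1540$, far from the predicted value,
and we have not tried to optimize it.

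\subsection{New results}

For every $d\ge3$ we show the following.
\begin{itemize}
\item The largest value of $\diff(\sigma)$, among matchings of length at most
$(1+\varepsilon)L$, has expectation at most $C\varepsilon^{1/1540}n$. This holds for
all $n$ and all $\varepsilon>0$ (Corollary~\ref{cor:main}).
\item More strongly, $\diff(\sigma)$ is bounded, for all $\sigma$ at once, by a small
random term plus a fixed multiple of $\exc(\sigma)$ (Theorem~\ref{thm:main}). The
bound therefore extends to fractional matchings and to adversarial perturbations of
the points.
\item Apart from a controlled set of defects, the tree of tight dual constraints can
be covered by disjoint long paths only to an extent that decays as a power of the
path length (Lemma~\ref{lem:paths}).
\end{itemize}

The proof has two halves. A matching can depart from $\sigma^*$ at no cost only by
moving along the tree toward its root, so each alternating cycle must sometimes use
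a pair outside the tree. Section~\ref{sec:paths} shows that this has to happen
often, and Section~\ref{sec:ties} shows that it is seldom very cheap.

\subsection{Related research}

Aldous proved asymptotic essential uniqueness for the assignment problem with
independent costs~\cite{Ald01}. Aldous, Bordenave, and Lelarge established the
scaling exponent $2$ for minimum spanning trees, including Euclidean
ones~\cite{ABL}. Krishnan and Ray proved uniqueness of the ground state for
randomly weighted matchings of $\mathbb{Z}^d$ in which vertices may be left
unmatched~\cite{KR}. When one color is replaced by Lebesgue measure, the optimal
stationary transport is unique~\cite{HS}. For two random samples, recent work has
addressed the concentration and fluctuations of the optimal cost~\cite{DMT,Fen}.

The exact identities in Section~\ref{sec:tree} are close to earlier work. We prove
them for completeness and do not claim them as new. Caracciolo, Sicuro, and
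Sportiello~\cite{CSS} study the spanning tree formed by a family of optimal
assignments, and conjecture that in the plane it is asymptotically a uniform
spanning tree. Mordant~\cite{Mor} changes variables to dual potentials and a tree,
for independent costs. Xu~\cite{Xu} gives an averaging identity that connects
two-sample and semi-discrete matching costs, and D\"utting, Feldman, and
Molina~\cite{DFM} give a duality between Poisson arrivals and exponential demands.
The dynamical argument of Section~\ref{sec:paths} adapts to a finite network the
method that Hutchcroft~\cite{Hut} used for ends of wired spanning forests.

\section{Applications}

Theorem~\ref{thm:main} provides, for each $\beta\in(0,1]$, a random variable $Z$
with $\E Z\le C\beta n$ such that every matching satisfies
\begin{equation}\label{eq:main}
\diff(\sigma)\le Z+C\beta^{-1539}\exc(\sigma).
\end{equation}
We describe two uses of this inequality before proving it.

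\subsection{Approximate transport plans}

Many algorithms for optimal transport return a doubly stochastic matrix of nearly
minimum cost. Such a matrix is a convex combination of matchings, and both sides
of~\eqref{eq:main} can be averaged over this combination. Take
$\beta=\varepsilon^{1/1540}$. Then a matrix of cost at most $L+\varepsilon n$ puts
expected mass at most $C\varepsilon^{1/1540}n$ outside the pairs of $\sigma^*$. So
an accuracy that is polynomial in $\delta$, and independent of $n$, suffices to
recover all but a $\delta$ fraction of the optimal pairs, whichever algorithm is
used.

\subsection{Imprecise points}

Let an adversary who sees all the points move them by a total distance of at most
$\varepsilon n$. The length of each matching changes by at most $\varepsilon n$, so
an optimal matching of the moved points has excess at most $2\varepsilon n$ on the
original ones. By~\eqref{eq:main}, the expected number of red points that change
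partners is at most $C\varepsilon^{1/1540}n$.

\section{Prices and the tree of tight pairs}
\label{sec:tree}

The dual of the assignment problem has many optimal solutions. To single one out,
we add one more independent uniform blue point $b_0$. We identify each blue point
with its index, and write $c_j(x)=|x-b_j|$.

\begin{definition}
A \emph{price vector} is a vector $u=(u_0,\dots,u_n)$ with $u_0=0$. It defines
\[
\varphi(x)=\min_j\bigl(c_j(x)-u_j\bigr),\qquad
\slack(x,j)=c_j(x)-u_j-\varphi(x)\ge0.
\]
A point $x$ is \emph{tight} to $j$ if $\slack(x,j)=0$. The \emph{cell} $V_j$ is the
set of points of $Q$ that are tight to $j$, and $m_j$ is its volume. For $x\in V_j$
we put $r(x)=c_j(x)$.
\end{definition}

Every level set of $c_j-c_k$ has volume zero when $j\ne k$. Hence the cells
partition $Q$ up to a null set. For the same reason, almost surely no cycle of
red--blue pairs has an alternating sum of lengths equal to zero. Therefore, for
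every price vector, the tight red--blue pairs form a forest.

\begin{lemma}\label{lem:tree}
Let $a_0,\dots,a_n$ be non-negative integers with sum $s$, and take $n+s$
independent uniform red points. Almost surely there is exactly one price vector
with the following properties.
\begin{enumerate}
\item Exactly $n$ red points are tight to two blue points each, and these $n$ pairs
of blue points are the edges of a spanning tree on $\{0,\dots,n\}$.
\item Each other red point is tight to one blue point, and $a_j$ of them are tight
to $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the transportation problem in which each red point ships one unit and
$b_j$ receives $a_j+n/(n+1)$. The support of an optimal vertex is a forest. Any $k$
blue points have total demand congruent to $-k/(n+1)$ modulo $1$, while each
component of the support has integer demand. So the support is connected.

Suppose that a red point has degree $t\ge2$ in the support. Its removal splits the
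blue points into groups of sizes $k_1,\dots,k_t$, and by the same congruence it ships
$1-k_i/(n+1)$ to the $i$th group. These amounts sum to $t-1$, so $t=2$. The red points
of degree two are thus the edges of a spanning tree on the blue points. Across each
incident edge, $b_j$ receives $1/(n+1)$ times the number of blue points on the far
side. This totals $n/(n+1)$, so $b_j$ has $a_j$ red neighbors of degree one.
Complementary slackness gives prices that make the whole support tight. No other
pair is tight, because tight pairs form a forest.

Conversely, given prices with the two properties, the amounts above define a
feasible shipment whose support is the set of tight pairs. It is therefore optimal,
and its support is tight for every optimal dual solution. As the support is
connected, it determines the prices.
\end{proof}

From now on $u$ is the price vector of Lemma~\ref{lem:tree} for $s=0$, and $T$ is
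its tree. The vertices of $T$ are blue points and its edges are red points. Any
assignment $\sigma$ of the red points to the blue points other than $k$ has length
\begin{equation}\label{eq:length}
\sum_i\varphi(x_i)+\sum_{j\ne k}u_j+\sum_i\slack(x_i,\sigma(i)).
\end{equation}
We can make the last sum zero by rooting $T$ at $k$ and assigning each edge to its
endpoint farther from the root. For $k=0$ this produces $\sigma^*$. Hence every
matching satisfies
\begin{equation}\label{eq:excess}
\exc(\sigma)=\sum_i\slack(x_i,\sigma(i)).
\end{equation}

\begin{lemma}\label{lem:cells}
For every $j$ and $t>0$ we have $\Pr(m_j<t)\le t$. Moreover,
$\E\int_Q r\le Cn$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:tree} labels each of $n+s$ red points, either as a tree edge or by a
single blue point. By symmetry, all $(n+s)!/(n!\prod_j a_j!)$ labelings are equally
likely. A given labeling in which the first $n$ points are the edges occurs exactly
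when each later point falls in its prescribed cell, for the prices determined by the
first $n$. So
\[
\E\prod_j(m_j/n)^{a_j}=\frac{n!\prod_j a_j!}{(n+s)!}.
\]
These are the moments of the uniform distribution on the simplex. Hence, for
$t\le n$, we have $\Pr(m_j<t)=1-(1-t/n)^n\le t$.

For the second claim, add a uniform red point $x_0$, and suppose that it lands in
$V_k$. Match it to $b_k$, and match the others by rooting $T$ at $k$. All these pairs
are tight, so this is the optimal matching of $n+1$ red and $n+1$ blue points. By
symmetry and~\eqref{eq:mean}, the length $r(x_0)$ of the pair containing $x_0$ has
expectation at most $C$.
\end{proof}

\begin{definition}
The \emph{facet} $F_{jk}$ is the set of points of $Q$ that are tight to $j$ and $k$
and to no other blue point. Let $F$ be the union of the facets, and let $dS$ be
surface measure. On $F_{jk}$ put $\theta=|\nabla c_j-\nabla c_k|$, and let $\nu$ be
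the measure $dS/\theta$ on $F$.
\end{definition}

\begin{lemma}\label{lem:law}
Given the blue points, $u$ has a density. Given the blue points and $u$, the law of
$(x_1,\dots,x_n)$ is proportional to $\nu^{\otimes n}$, restricted to the tuples
whose facets form a spanning tree.
\end{lemma}

\begin{proof}
Fix a spanning tree with labeled edges $j_ik_i$, $1\le i\le n$. For any positions of
the red points, the equations
\[
u_{j_i}-u_{k_i}=t_i:=c_{j_i}(x_i)-c_{k_i}(x_i)
\]
determine a price vector. By Lemma~\ref{lem:tree}, up to a null event, $T$ is the
fixed tree exactly when $x_i\in F_{j_ik_i}$ for all $i$, the facets being those of
this price vector. The gradient of $c_{j_i}-c_{k_i}$ is nonzero almost everywhere, so
the coarea formula turns $dx_i$ into $dt_i\,dS(x_i)/\theta(x_i)$. The linear map from
$(u_1,\dots,u_n)$ to $(t_1,\dots,t_n)$ has determinant $\pm1$. On this event the
joint law is therefore $n^{-n}\,du\prod_i\nu(dx_i)$. Sum over the labeled trees.
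\end{proof}

In other words, given the prices, $T$ is a random spanning tree whose probability is
proportional to the product of the \emph{conductances} $\nu(F_{jk})$ of its edges.

Since $u$ has a density, almost surely each equation $c_j-c_k=u_j-u_k$ defines either
the empty set or a smooth sheet of a hyperboloid on which $\theta>0$, and different
sheets meet in sets of surface measure zero. Up to such sets, the boundary of each
cell consists of facets and pieces of $\partial Q$. We assume this from now on.

\section{The electrical network}

We have no uniform lower bound on individual conductances. In its place we use an
averaged upper bound on $\theta\,dS$, which holds deterministically.

\begin{lemma}\label{lem:kink}
Every smooth function $\psi\ge0$ on $\R^d$ satisfies
\[
\int_F\psi\,\theta\,dS\le\int_Q\Bigl(|\nabla\psi|+\frac{d-1}{r}\,\psi\Bigr).
\]
\end{lemma}

\begin{proof}
Apply the divergence theorem to $\psi\nabla c_j$ on $V_j$, and sum over $j$. This
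field is bounded, so its singularity at $b_j$ contributes nothing. Its divergence is
at most the integrand on the right, because $|\nabla c_j|=1$ and
$\Delta c_j=(d-1)/c_j$. The outward normal of $V_j$ on $F_{jk}$ is
$(\nabla c_j-\nabla c_k)/\theta$, so the two fluxes through this facet add up to
$\psi\theta$. The flux through $\partial Q$ is non-negative, because $Q$ is convex
and contains $b_j$.
\end{proof}

Let $W=1+1/r$ on $Q$ and $W=0$ elsewhere. Wherever $1/r>1$ we are in the unit ball
around the corresponding blue point, so $\int W\le Cn$. Taking $\psi=1$ in
Lemma~\ref{lem:kink} gives
\begin{equation}\label{eq:total}
\int_F\theta\,dS\le Cn.
\end{equation}

\begin{definition}
For $A\ge1$, let $\Omega_A$ be the set of $x\in Q$ such that $W$ has average at most
$A$ on every ball centered at $x$. We regard a function $f$ on the blue points also
as the function on $Q$ that equals $f_j$ on $V_j$. Its average on a set
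$S\subseteq Q$ is $f_S$, and its \emph{energy} is
$\En(f)=\sum_{j<k}\nu(F_{jk})(f_j-f_k)^2$.
\end{definition}

The Hardy--Littlewood maximal inequality~\cite{Ste} gives
\begin{equation}\label{eq:maximal}
|Q\setminus\Omega_A|\le Cn/A.
\end{equation}
The next lemma says that large subsets of $\Omega_A$ have large capacity, whatever
their shape.

\begin{lemma}\label{lem:capacity}
If $S\subseteq\Omega_A$ has volume $v>0$, then every $f$ satisfies
\[
(f_S-f_Q)^2\le CA\,\max(v^{-1},v^{-1/3})\,\En(f).
\]
\end{lemma}

\begin{proof}
Let $K(y)=v^{-1}\int_S|x-y|^{1-d}\,dx$, a continuous function. A smooth function $g$
on a cube obeys $|g(x)-g_Q|\le C\int_Q|x-y|^{1-d}|\nabla g(y)|\,dy$
\cite[Lemma~7.16]{GiT}. Average this over $x\in S$, and extend it to functions of
bounded variation by smooth approximation. Writing $[f]$ for the jump of $f$ across a
facet, and applying the Cauchy--Schwarz inequality, we get
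\[
(f_S-f_Q)^2\le C\Bigl(\int_FK\,|[f]|\,dS\Bigr)^2
\le C\,\En(f)\int_FK^2\theta\,dS.
\]
The Fourier transform of $|x|^{1-d}$ is a constant multiple of $1/|\zeta|$, so
Plancherel's theorem gives $\int|\nabla K|^2\le C/v$. Apply Lemma~\ref{lem:kink} to
the squares of mollifications of $K$ and pass to the limit. This gives
\[
\int_FK^2\theta\,dS\le\int|\nabla K|^2+C\int K^2W\le \frac Cv+C\int K^2W.
\]

To bound the last integral, let $x,x'\in S$ be at distance $t$. If $y$ is at least as
close to $x$ as to $x'$, then
\[
|x-y|^{1-d}|x'-y|^{1-d}\le|x-y|^{1-d}\max(|x-y|,t/2)^{1-d}.
\]
The right side is a decreasing function of $|x-y|$, and because $d\ge3$ its integral
over $y$ is at most $Ct^{2-d}$. It is a mixture of indicators of balls centered at
$x\in\Omega_A$, so its integral against $W$ is at most $CAt^{2-d}$. The other
half-space is symmetric. Hence
\[
\int K^2W\le\frac{CA}{v^2}\int_S\int_S|x-x'|^{2-d}\,dx\,dx'\le CA\,v^{2/d-1},
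\]
since the inner integral is largest when $S$ is replaced by a ball of volume $v$
centered at $x'$. Finally, $v^{2/d-1}\le\max(v^{-1},v^{-1/3})$.
\end{proof}

\section{Long paths in the tree}
\label{sec:paths}

Fix $\beta\in(0,1]$, and put $\Omega=\Omega_{\beta^{-2}}$ and
$\ell=\lceil\beta^{-76}\rceil$.

\begin{definition}
A blue point $j$ is \emph{good} if $|V_j\cap\Omega|\ge\beta$, and \emph{bad}
otherwise. An edge $x_i$ of $T$ is \emph{wide} if $\theta(x_i)\ge\beta^4$, and
\emph{narrow} otherwise. The \emph{defects} of a path in $T$ are its bad vertices and
its narrow edges. Let $\Pi(T)$ be the largest number of vertex-disjoint paths in $T$
that each have $6\ell$ edges and at most $\ell/2$ defects.
\end{definition}

A bad point has $m_j<2\beta$ or $|V_j\setminus\Omega|>\beta$. So
Lemma~\ref{lem:cells} and~\eqref{eq:maximal} give
\begin{equation}\label{eq:bad}
\E\,\#\{j\text{ bad}\}\le C\beta n,\qquad
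\sum_{j\text{ bad}}m_j\le\beta(n+1)+|Q\setminus\Omega|\le C\beta n.
\end{equation}

For the rest of this section, condition on the blue points and on $u$. Join $j$ and
$k$ by two parallel edges, one wide and one narrow. Their conductances are the
$\nu$-measures of the parts of $F_{jk}$ where $\theta\ge\beta^4$ and where
$\theta<\beta^4$. Write $\kappa_e$ for the conductance of an edge $e$. By
Lemma~\ref{lem:law}, $T$ is a spanning tree of this multigraph, drawn with
probability proportional to $w(T)=\prod_{e\in T}\kappa_e$. On the wide parts
$1/\theta\le\beta^{-8}\theta$, so~\eqref{eq:total} gives
\begin{equation}\label{eq:wide}
\sum_{e\text{ wide}}\kappa_e\le C\beta^{-8}n.
\end{equation}

Consider the continuous-time random walk that, when at $j$, crosses each incident
edge $e$ at rate $\kappa_e/m_j$. Its stationary distribution is $(m_j/n)$. We stop it
at an independent exponential time of mean $\tau=\beta^9n$. This time is short enough
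that the walk crosses few wide edges. As we now show, it is long enough for the walk
to hit any given large set.

\begin{lemma}\label{lem:hit}
Let $\Gamma$ be a set of blue points, at least $\ell/2$ of them good. From any good
starting point, the walk avoids $\Gamma$ with probability at most $C\beta$.
\end{lemma}

\begin{proof}
Let $f_j$ be the probability of avoiding $\Gamma$ from $j$. Then $f=0$ on $\Gamma$,
and for $j\notin\Gamma$,
\[
\sum_k\nu(F_{jk})(f_j-f_k)=m_j(1-f_j)/\tau.
\]
Multiplying by $f_j$ and summing gives
$\En(f)=\sum_jm_jf_j(1-f_j)/\tau\le\beta^{-9}f_Q$.

Apply Lemma~\ref{lem:capacity} to $S=\Omega\cap\bigcup_{j\in\Gamma}V_j$, which has
volume at least $\beta^{-75}/2$ and on which $f$ vanishes. We get
$f_Q^2\le C\beta^{23}\En(f)\le C\beta^{14}f_Q$. Therefore $f_Q\le C\beta^{14}$ and
$\En(f)\le C\beta^5$. Now let $k$ be good, and apply the same lemma to
$S=V_k\cap\Omega$. It gives $(f_k-f_Q)^2\le C\beta^{-3}\En(f)\le C\beta^2$, so
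$f_k\le C\beta$.
\end{proof}

\begin{lemma}\label{lem:paths}
$\E[\ell\,\Pi(T)]\le C\beta n$.
\end{lemma}

\begin{proof}
Start the walk from its stationary distribution, independently of $T$, and direct $T$
toward the starting point. We let the tree evolve by the rule of Aldous and
Broder~\cite{Ald90,Bro}. When the walk crosses an edge $e$ from $j$ to $k$, we make
$e$ the outgoing edge of $j$ and delete the outgoing edge of $k$. The tree is then
always directed toward the current position of the walk.

Our initial distribution gives the state $(T,k)$ weight $m_kw(T)$, and it is
stationary. Indeed, the flow out of this state is
$w(T)\sum_{e'\ni k}\kappa_{e'}$. For each edge $e'$ at $k$, exactly one transition
into the state deletes $e'$. It comes from the tree $T-e+e'$, where $e$ is the last
edge on the path in $T$ from the other end of $e'$ to $k$, and it carries flow
$w(T-e+e')\kappa_e=w(T)\kappa_{e'}$. So the flows balance. In particular, the tree
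$T'$ present when the walk stops has the same law as $T$.

A vertex that the walk never visited has the same outgoing edge in $T$ and $T'$. For
a visited vertex other than the final root, the outgoing edge in $T'$ is the one by
which the walk last left it, and it leads to another visited vertex.

Let $X$ be the number of times that the walk crosses a wide edge. Let $Y$ be the
number of vertices $v$ for which the directed path of $T$ starting at $v$ has at least
$\ell$ vertices, and the first $\ell$ of them are unvisited and include at least
$\ell/2$ good ones.

Consider one of the paths counted by $\Pi(T')$. It contains a directed subpath
$v_0\to v_1\to\dots\to v_{3\ell}$. If $v_{2\ell}$ was visited, then the walk crossed
the last $\ell$ edges of this subpath, and at least $\ell/2$ of them are wide. If not,
then $v_0,\dots,v_{2\ell}$ are all unvisited and form a directed path of $T$, so each
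of $v_0,\dots,v_{\ell}$ is counted by $Y$. The paths are disjoint, and therefore
\[
\ell\,\Pi(T')\le2X+Y.
\]

By stationarity and~\eqref{eq:wide},
$\E X=(2\tau/n)\sum_{e\text{ wide}}\kappa_e\le C\beta n$. By~\eqref{eq:bad}, the walk
starts at a bad point with probability at most $C\beta$. Given $T$ and a good starting
point, the first $\ell$ vertices on the path from $v$ form a fixed set, so
Lemma~\ref{lem:hit} shows that $v$ is counted by $Y$ with probability at most
$C\beta$. Hence $\E Y\le C\beta n$.
\end{proof}

\section{Pairs of small slack}
\label{sec:ties}

We now bound the number of pairs that are almost tight without being tight. We no
longer condition on the blue points or the prices.

\subsection{Near ties for fixed prices}

\begin{definition}
Let $\phi=\min_j(c_j+t_j)$, where $j$ ranges over some of the blue points and the
$t_j$ are constants. A point $x$ is an \emph{$(\eta,\gamma)$-tie} of $\phi$ if some $j$
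attains the minimum at $x$, some $l$ comes within $\eta$ of it, and
$|\nabla c_j(x)-\nabla c_l(x)|\ge\gamma$. For $0<\lambda\le1$, the
\emph{$\lambda$-grid} is a fixed partition of $Q$ into congruent axis-parallel cubes
with side between $\lambda/2$ and $\lambda$.
\end{definition}

\begin{lemma}\label{lem:ties}
Let $0<\gamma\le1$, and assign to each cube $q$ of the $\lambda$-grid a function
$\phi_q$ of the above form. The points that are $(\eta,\gamma)$-ties of the function
assigned to their cube have total volume at most
\[
Cn\Bigl(\lambda^d+\frac{\eta}{\gamma^2\lambda}\Bigr).
\]
\end{lemma}

\begin{proof}
The cubes within distance $\lambda$ of a blue point have total volume at most
$Cn\lambda^d$. Let $q$ be any other cube and write $\phi=\phi_q$. It suffices to show
that the ties in $q$ have volume at most $C\lambda^{d-1}\eta/\gamma^2$. Put
$t=4\sqrt d\,\eta/\gamma$. We may assume that $t\le\gamma\lambda/(4\sqrt d)$, since
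otherwise the bound is trivial. Within distance $t$ of $q$, the second derivative of
each $c_j$ in a unit direction is at most $2/\lambda$.

Let $x\in q$ be a tie at which $\phi$ is differentiable, so that
$\nabla\phi(x)=\nabla c_j(x)$. For one of the $2d$ signed coordinate directions $e$ we
have $\partial_ec_l(x)\le\partial_e\phi(x)-\gamma/\sqrt d$. Bounding $\phi(x+te)$ by
the term of index $l$ gives
\begin{equation}\label{eq:drop}
\phi(x+te)\le\phi(x)+\eta+t\,\partial_ec_l(x)+\frac{t^2}\lambda
\le\phi(x)+t\,\partial_e\phi(x)-\frac{t\gamma}{2\sqrt d}.
\end{equation}
Take a line in direction $e$ that enters $q$ at $y$. The function
$G(s)=\phi(y+se)-s^2/\lambda$ is concave, with $|G'|\le4$, from $s=0$ until distance
$t$ after the line leaves $q$. If~\eqref{eq:drop} holds at $x=y+se$, then concavity
gives $G'(s)-G'(s+t)\ge\gamma/(2\sqrt d)$. This difference is non-negative for all
$s$, and its integral across the cube is at most $8t$. So~\eqref{eq:drop} holds on a
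subset of the line of length at most $16\sqrt d\,t/\gamma=64d\eta/\gamma^2$. Integrate
over the lines and sum over the directions.
\end{proof}

\subsection{Near ties for the optimal prices}

Two obstacles prevent us from applying Lemma~\ref{lem:ties} directly to $\varphi$ at a
red point. The prices depend on that red point, and two blue points may be seen from
it in almost the same direction. We deal with the second obstacle first.

\begin{definition}
Let $0<\xi\le1$. A point $x$ is \emph{$\xi$-aligned} if there are distinct blue points
$j,k$ within distance $2/\xi$ of $x$ with $|\nabla c_j(x)-\nabla c_k(x)|<\xi^4$. A blue
point $l$ is \emph{$\xi$-thin} if the part of $V_l$ within distance $\xi^{-2}$ of $b_l$
has volume less than $\xi$.
\end{definition}

Summing over pairs of blue points, for each fixed $x$ we have
\begin{equation}\label{eq:aligned}
\Pr(x\text{ is $\xi$-aligned})\le C\xi^{-2d}\xi^{4(d-1)}\le C\xi.
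\end{equation}
A $\xi$-thin point has $m_l<2\xi$ or $\int_{V_l}r\ge1/\xi$. So by
Lemma~\ref{lem:cells},
\begin{equation}\label{eq:thin}
\E\,\#\{l\text{ is $\xi$-thin}\}\le C\xi n.
\end{equation}
In the next two lemmas, $\xi$ is smaller than a suitable constant depending on $d$,
and we write $D=1/\xi$ and $\gamma=\xi^4$.

\begin{lemma}\label{lem:angle}
Suppose that $x$ is tight to $j$ and is not $\xi$-aligned. If $l\ne j$ is not
$\xi$-thin and $c_l(x)\le D$, then $|\nabla c_j(x)-\nabla c_l(x)|\ge\gamma$.
\end{lemma}

\begin{proof}
Suppose not. Write $a=c_j(x)$, $a'=c_l(x)$, and $s=|b_j-b_l|$. Since $x$ is not
aligned, $a>2D$, and so $s\ge a-a'\ge a/2\ge D$. The law of cosines gives
$s^2\le(a-a')^2+aa'\gamma^2$, whence $s-(a-a')\le D\gamma^2$. As $x$ is tight to $j$,
we have $u_j-u_l\ge a-a'$. Therefore every $z\in V_l$ satisfies
\[
c_j(z)-c_l(z)\ge u_j-u_l\ge s-D\gamma^2.
\]
Write $z=b_l+\rho\omega$ with $|\omega|=1$, and let $e=(b_l-b_j)/s$. Then
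$c_j(z)^2=(\rho+s)^2-\rho s|\omega-e|^2$, so
\[
D\gamma^2\ge\rho+s-c_j(z)\ge\frac{\rho s\,|\omega-e|^2}{2(\rho+s)}.
\]
For $\rho\le D^2$ this gives
$\rho^2|\omega-e|^2\le2\gamma^2(D\rho+D\rho^2/s)\le4\gamma^2D^4$. The part of $V_l$
within distance $D^2$ of $b_l$ thus lies within $2\gamma D^2$ of a segment of length
$D^2$. Its volume is at most $CD^{2d}\gamma^{d-1}\le C\xi^2<\xi$, contradicting the
assumption that $l$ is not thin.
\end{proof}

\begin{lemma}\label{lem:slack}
There is a random variable $Z_\xi$, with $\E Z_\xi\le C\xi n$, such that every matching
$\sigma$ has at most $Z_\xi+2\xi^{-19}\exc(\sigma)$ pairs that are not tight.
\end{lemma}

\begin{proof}
Let $\eta=\xi^{19}$. Call a red point $x$ \emph{exceptional} if it is not
$\xi$-aligned, its partner in $\sigma^*$ is within distance $D$, and some blue point
$l$ that is not $\xi$-thin has $c_l(x)\le D$ and $0<\slack(x,l)\le\eta$.

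By~\eqref{eq:excess}, at most $\exc(\sigma)/\eta$ pairs of $\sigma$ have slack greater
than $\eta$. At most $\xi(2L+\exc(\sigma))$ red points are farther than $D$ from their
partner in $\sigma$ or in $\sigma^*$. Every other non-tight pair of $\sigma$ contains
an aligned red point, a thin blue point, or an exceptional red point. In view
of~\eqref{eq:mean}, \eqref{eq:aligned}, and~\eqref{eq:thin}, it remains to prove that
$x=x_n$ is exceptional with probability at most $C\xi$.

Fix all points except $x$. For $j\ne k$, let $\Lambda_{jk}$ be the minimum length of an
assignment of $x_1,\dots,x_{n-1}$ to the blue points other than $j$ and $k$. The
functions
\[
\phi_k=\min_{j\ne k}(c_j+\Lambda_{jk})
\]
do not depend on the position of $x$. The partner $p(x)$ of $x$ in $\sigma^*$ is the
index that attains $\phi_0(x)$.

We claim that an exceptional $x$ is an $(\eta,\gamma)$-tie of $\phi_0$ or of
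$\phi_{p(x)}$. Let $l$ be the blue point that makes it exceptional. Deleting the edge
$x$ splits $T$ into two components, one containing $0$ and the other containing $p(x)$.
Let $j$ be the endpoint of $x$ in the component of $l$, and let $k$ be whichever of $0$
and $p(x)$ lies in the other component. Note that $j\ne l$, since $x$ is not tight to
$l$. As in~\eqref{eq:length}, there is a number $B$, not depending on $i$, such that
$\Lambda_{ik}\ge B-u_i$ for all $i\ne k$. Equality holds when $i$ is in the component
of $l$, because rooting the two components at $i$ and $k$ gives an assignment that uses
only tight pairs. Consequently
\[
c_i(x)+\Lambda_{ik}\ge B+\varphi(x)+\slack(x,i),
\]
with equality for $i=j$ and $i=l$. So $j$ attains $\phi_k(x)$ and $l$ comes within
$\eta$ of it. Lemma~\ref{lem:angle} supplies the condition on gradients, proving the
claim.

Let $\eta'=2\sqrt d\,\xi^{10}\ge\eta$. By Lemma~\ref{lem:ties} with $\lambda=\xi$, the
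$(\eta',\gamma)$-ties of $\phi_0$ have volume at most $C\xi n$. Let $U$ be the set of
all other exceptional positions of $x$. Each $x\in U$ is an $(\eta,\gamma)$-tie of
$\phi_{p(x)}$.

Suppose that $x,x'\in U$ lie in the same cube of the $\xi^{10}$-grid and that
$p(x)\ne p(x')$. Since $\phi_0$ and the $c_j$ are $1$-Lipschitz, $p(x')$ comes within
$2|x-x'|\le\eta'$ of attaining $\phi_0(x)$. Both $p(x)$ and $p(x')$ are within distance
$2D$ of $x$, which is not aligned. This makes $x$ an $(\eta',\gamma)$-tie of $\phi_0$,
a contradiction. Thus $p$ takes at most one value on the part of $U$ in each cube.
Assign to each cube the corresponding function $\phi_p$, or $\phi_0$ if the cube misses
$U$. Lemma~\ref{lem:ties}, with $\lambda=\xi^{10}$, now gives
\[
|U|\le Cn\bigl(\xi^{10d}+\xi^{19-8-10}\bigr)\le C\xi n.
\]
As $x$ is uniform in a cube of volume $n$, the lemma follows.
\end{proof}

\section{The power law}

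We can now combine the two halves of the argument.

\begin{theorem}\label{thm:main}
Let $d\ge3$. For every $n$ and every $\beta\in(0,1]$ there is a random variable $Z$,
with $\E Z\le C\beta n$, such that almost surely every matching $\sigma$ satisfies
\[
\diff(\sigma)\le Z+C\beta^{-1539}\exc(\sigma).
\]
\end{theorem}

\begin{proof}
We may assume that $\beta$ is smaller than any given constant depending on $d$, since
otherwise $Z=n$ will do. Use the notation of Section~\ref{sec:paths}, and let
$\xi=\beta^{77}$.

For each $i$ with $\sigma(i)\ne\sigma^*(i)$, draw an arc from $\sigma^*(i)$ to
$\sigma(i)$. The arcs form disjoint directed cycles on $\diff(\sigma)$ blue points. If
$x_i$ is tight to $\sigma(i)$, its arc is the edge $x_i$ of $T$, directed toward $0$. So
every cycle contains a non-tight arc. Let $N$ be the number of non-tight arcs. Deleting
them leaves $N$ vertex-disjoint paths of $T$. Cut these into vertex-disjoint pieces of
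$6\ell+1$ vertices each, with at most $6\ell$ vertices left over from each path.

Let $R$ be the total number of defects in the pieces. At most $2R/\ell$ pieces have more
than $\ell/2$ defects, and there are at most $\Pi(T)$ others. Hence
\[
\diff(\sigma)\le6\ell N+7\ell\,\Pi(T)+14R.
\]
The endpoints of an edge $x_i$ in a piece are its partners in $\sigma^*$ and $\sigma$.
If the edge is narrow, then either $x_i$ is $\beta$-aligned or one of these partners is
farther than $2/\beta$ from it. Therefore
\[
R\le R_0+\beta\exc(\sigma),\qquad
R_0=\#\{j\text{ bad}\}+\#\{i:x_i\text{ is $\beta$-aligned}\}+\beta L.
\]
We have $\E R_0\le C\beta n$ by~\eqref{eq:mean}, \eqref{eq:bad},
and~\eqref{eq:aligned}. By Lemma~\ref{lem:slack},
$N\le Z_\xi+2\xi^{-19}\exc(\sigma)$. Put
\[
Z=6\ell Z_\xi+7\ell\,\Pi(T)+14R_0.
\]
Since $\ell\xi\le2\beta$, Lemmas~\ref{lem:paths} and~\ref{lem:slack} give
$\E Z\le C\beta n$. The coefficient of $\exc(\sigma)$ is at most
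$C\ell\xi^{-19}\le C\beta^{-76-19\cdot77}=C\beta^{-1539}$.
\end{proof}

\begin{corollary}\label{cor:main}
Let $d\ge3$. For every $n$ and every $\varepsilon>0$,
\[
\E\max\{\diff(\sigma):\exc(\sigma)\le\varepsilon L\}\le C\varepsilon^{1/1540}\,n.
\]
Consequently, for all $\delta,t\in(0,1)$, with probability at least $1-t$ every matching
with $\diff(\sigma)\ge\delta n$ has length at least
$\bigl(1+(t\delta/C)^{1540}\bigr)L$.
\end{corollary}

\begin{proof}
The first claim is trivial for $\varepsilon>1$. Otherwise take
$\beta=\varepsilon^{1/1540}$ in Theorem~\ref{thm:main}, and use~\eqref{eq:mean}. The
second claim follows from the first by Markov's inequality.
\end{proof}

The true exponent remains unknown, and so does the question of whether it is the same in
all dimensions. Much of our loss comes from controlling the lengths of pairs by their
first moment alone. Our proof also does not cover the plane, where both~\eqref{eq:mean}
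and the integral estimate in Lemma~\ref{lem:capacity} fail, or matchings of uncolored
points, for which we have no analogue of Lemma~\ref{lem:law}.

{\small\raggedright
\begin{thebibliography}{99}

\bibitem{AKT}
M.~Ajtai, J.~Koml\'os, and G.~Tusn\'ady.
On optimal matchings.
\emph{Combinatorica} 4:259--264, 1984.

\bibitem{Ald90}
D.~J. Aldous.
The random walk construction of uniform spanning trees and uniform labelled trees.
\emph{SIAM J. Discrete Math.} 3:450--465, 1990.

\bibitem{Ald01}
D.~J. Aldous.
The $\zeta(2)$ limit in the random assignment problem.
\emph{Random Structures Algorithms} 18:381--418, 2001.

\bibitem{ABL}
D.~J. Aldous, C.~Bordenave, and M.~Lelarge.
Near-minimal spanning trees: a scaling exponent in probability models.
\emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 44:962--976, 2008.

\bibitem{AP}
D.~J. Aldous and A.~G. Percus.
Scaling and universality in continuous length combinatorial optimization.
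\emph{Proc. Natl. Acad. Sci. USA} 100:11211--11215, 2003.

\bibitem{Bro}
A.~Broder.
Generating random spanning trees.
\emph{Proc. 30th IEEE Symp. Foundations of Computer Science}, pp.~442--447, 1989.

\bibitem{CSS}
S.~Caracciolo, G.~Sicuro, and A.~Sportiello.
Spanning trees in the assignment problem: two theorems and two conjectures.
arXiv:2608.22308, 2026.

\bibitem{DMT}
M.~D'Achille, F.~Mattesini, and D.~Trevisan.
Concentration for random Euclidean combinatorial optimization.
arXiv:2602.21851, 2026.

\bibitem{DFM}
P.~D\"utting, M.~Feldman, and M.~Molina.
Optimal online stochastic matching.
arXiv:2610.19866, 2026.

\bibitem{Fen}
S.~Feng.
Fluctuations of the quadratic matching cost on the flat torus: dimensions five and
higher.
arXiv:2610.14304, 2026.

\bibitem{GiT}
D.~Gilbarg and N.~S. Trudinger.
\emph{Elliptic Partial Differential Equations of Second Order}, 2nd edition.
Springer, 1983.

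\bibitem{GT}
M.~Goldman and D.~Trevisan.
Convergence of asymptotic costs for random Euclidean matching problems.
\emph{Probab. Math. Phys.} 2, 2021. arXiv:2009.04128.

\bibitem{HS}
M.~Huesmann and K.-T. Sturm.
Optimal transport from Lebesgue to Poisson.
\emph{Ann. Probab.} 41:2426--2478, 2013.

\bibitem{Hut}
T.~Hutchcroft.
Interlacements and the wired uniform spanning forest.
\emph{Ann. Probab.} 46:1170--1200, 2018.

\bibitem{KR}
K.~Krishnan and G.~Ray.
Uniqueness and CLT for the ground state of the disordered monomer-dimer model on
$\mathbb{Z}^d$.
Preprint, 2024.

\bibitem{Mor}
G.~Mordant.
A central limit theorem for the random assignment problem.
arXiv:2608.05123, 2026.

\bibitem{Ste}
E.~M. Stein.
\emph{Singular Integrals and Differentiability Properties of Functions}.
Princeton University Press, 1970.

\bibitem{Xu}
Y.~Xu.
Random matching between distinct distributions in two dimensions.
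arXiv:2610.40509, 2026.

\end{thebibliography}}

\end{document}
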